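\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\rm{(\roman*)}}

\DeclareMathOperator{\wdt}{wd}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sm}{\smallsetminus}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{qu}{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Finitely generated simple amenable $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

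\begin{abstract}
Much work has gone into deciding when all maximal subgroups of a finitely generated amenable torsion group have finite index. We show that, even in a $p$-group, it can happen that none of them does. For every prime $p$ there are continuum many infinite finitely generated simple amenable $p$-groups.

The groups do not come from actions on rooted trees or Cantor sets. They are obtained by passing back and forth between virtually abelian groups and cubulated hyperbolic groups whose finite subgroups are $p$-groups.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated non-trivial group always has maximal subgroups, and their indices are the degrees of its primitive actions. In a $p$-group, that is, a group in which the order of every element is a power of the prime $p$, these actions come in two very different kinds. A maximal subgroup of finite index is normal of index $p$. One of infinite index is not normal and is dense in the profinite topology. How much of the behaviour of finite $p$-groups survives in finitely generated ones is therefore largely a question about their maximal subgroups.

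Without further assumptions very little survives. Olshanskii \cite{OlBook} constructed infinite finitely generated simple $p$-groups, among them the Tarski monsters, but none of these is known to be amenable. The classical amenable examples behave in the opposite way. Grigorchuk's $p$-groups of intermediate growth \cite{Gri} are residually finite, and Pervova \cite{Pervova} proved that the torsion Grigorchuk groups lie in the class $\MF$ of groups whose maximal subgroups all have finite index. By the theorem of Margulis and Soifer \cite{MS}, the finitely generated linear groups in $\MF$ are the virtually soluble ones, so membership in $\MF$ can be read as a sign that a group is small.

Branch groups outside $\MF$ were first found by Bondarenko \cite{Bondarenko}. Francoeur and Garrido \cite{FG} showed that some of them have intermediate growth. They described all maximal subgroups of the non-torsion \v{S}uni\'c groups on the binary tree, and drew attention to the contrast with the $2$-groups studied by Pervova. Garciarena and Petschick \cite{GP} later found a torsion branch group outside $\MF$. All of these groups are residually finite, so they still have maximal subgroups of finite index.

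Infinite finitely generated amenable groups with no such subgroups do exist. The first simple ones are due to Juschenko and Monod \cite{JM}, and Nekrashevych \cite{Nek} constructed simple torsion groups of intermediate growth; see \cite{Zhang,OpenAI} for recent developments. However, the groups of \cite{JM,Nek} owe their simplicity to the alternating groups that they contain, so they have elements of every prime order. As far as we know, it has been open whether an infinite finitely generated amenable $p$-group must have a non-trivial finite quotient. Our main result is that it need not.

\begin{thm}\label{thm:main}
For every prime $p$ there are continuum many pairwise non-isomorphic infinite finitely generated simple amenable $p$-groups.
\end{thm}

A simple group acts faithfully on the cosets of each of its proper subgroups, so we obtain the strongest possible failure of $\MF$.

\begin{cor}
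For every prime $p$ there is an infinite finitely generated amenable $p$-group whose maximal subgroups all have infinite index and trivial core. In particular, it is a primitive group with trivial Frattini subgroup.
\end{cor}

A non-trivial finitely generated perfect $p$-group has a simple quotient, and this quotient must be infinite. We therefore concentrate on perfect groups, and deduce Theorem \ref{thm:main} from the following.

\begin{thm}\label{thm:perfect}
Let $p$ be a prime and let $\mathcal S$ be a countable family of infinite simple groups. There is a non-trivial finitely generated perfect amenable $p$-group with no quotient isomorphic to a member of $\mathcal S$.
\end{thm}

The group is a direct limit of finitely presented perfect groups. At each stage we give one more element $p$-power order and we create one more F\o lner set. For the second task we take a F\o lner set in a virtually abelian quotient and force the subgroup generated by its loops to be finite. F\o lner sets built from large finite subgroups appear in the lacunary hyperbolic groups of Olshanskii, Osin and Sapir \cite{OOS}.

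The difficulty is that these finite subgroups have to be $p$-groups. Agol, Groves and Manning \cite[Appendix]{Agol} make quasiconvex subgroups finite by repeated Dehn filling, but this gives no control over the primes that occur. Nor can we work inside a pro-$p$ group, since our groups are perfect.

Instead we carry through the induction a piece of linear data that we call a \emph{frame}. This is a homomorphism to a permutational wreath product $\FF_p[\Omega]\rtimes Q$, with $Q$ virtually abelian, in which the lamps remember the position of the lamplighter, as they do in the Magnus embedding. From a frame we build an explicit cubulated hyperbolic group in which the required subgroup is a finite $p$-group. There we kill a power of an element. From the walls of the quotient we then recover a new frame.

Several ingredients adapt earlier ideas. The use of retractions to build negatively curved complexes of finite groups is due to Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}, and was carried out for $p$-groups in \cite{ABJLMS}. Joining hyperplanes in pairs across a relator goes back to Wise \cite{Wise}. Taking the quotient of a cube complex by the kernel of a Dehn filling follows Groves and Manning \cite{GM} and Einstein and Groves \cite{EG}. Our way of removing unwanted torsion from virtually abelian quotients is a variant of arguments of Linnell, Okun and Schick \cite{LOS} and Schreve \cite{Schreve}.

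The construction gives no useful upper bound on growth, and we leave the following open.

\begin{qu}
Is there an infinite finitely generated simple $p$-group of intermediate growth?
\end{qu}

Section \ref{sec:prelim} collects the results that we quote and defines frames. In Section \ref{sec:finite} we construct the finite $p$-groups from which the hyperbolic groups of Section \ref{sec:hyp} are assembled. Section \ref{sec:kill} deals with killing a power of an element, and Section \ref{sec:abelian} with the return to virtually abelian groups. Theorems \ref{thm:main} and \ref{thm:perfect} are proved in Section \ref{sec:limit}.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Convention.} The prime $p$ is fixed throughout. Groups act on the left, $\FF_p[\Omega]$ is the permutation module with basis $\Omega$, and a cocycle satisfies $c(gh)=c(g)+gc(h)$. An action is \emph{geometric} if it is proper and cocompact.

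\subsection{Cube complexes}
Cube complexes are finite-dimensional, and distances between vertices are measured in the $1$-skeleton. Let $Y$ be a CAT(0) cube complex. A halfspace $\fh$ is the set of vertices on one side of a hyperplane $\hat\fh$, and $\fh^*$ is its complement. We write $N(h)$ for the carrier of a hyperplane $h$. A hyperplane \emph{crosses} a subcomplex if it is dual to one of its edges. We use the following standard facts freely (see for instance \cite{Genevois,HW}).
\begin{itemize}
\item Carriers and connected locally convex subcomplexes are convex.
\item Finitely many pairwise intersecting convex subcomplexes have a common vertex, and two disjoint ones are separated by a hyperplane.
\item Two edges at a vertex span a square if and only if their hyperplanes cross.
\item If $C$ is convex, the hyperplanes separating the nearest point projections of $x$ and $y$ to $C$ are those that cross $C$ and separate $x$ from $y$.
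\end{itemize}

An \emph{$(r,s)$-grid} consists of hyperplanes $h_1,\dots,h_r$ and $k_1,\dots,k_s$ such that every $h_i$ crosses every $k_j$ and, in each of the two sequences, every inner term separates its two neighbours.

\begin{thm}[{\cite[Theorem 3.3]{Genevois}}]\label{thm:grid}
A CAT(0) cube complex is hyperbolic if it contains no $(r,r)$-grid for some $r$.
\end{thm}

Let $M(Y)$ be the $\FF_p$-vector space spanned by the halfspaces of $Y$, subject to the relations $\fh^*=-\fh$. For vertices $x,y$ let $b_Y(x,y)\in M(Y)$ be the sum of the halfspaces that contain $y$ but not $x$. Then $b_Y(x,y)+b_Y(y,w)=b_Y(x,w)$.

\begin{defn}
A \emph{wall map} $f\colon Y\to Y'$ is a map of vertex sets such that, for an oriented edge $(x,y)$ of $Y$, the vector $b_{Y'}(fx,fy)$ depends only on the halfspace that the edge enters.
\end{defn}

Equivalently, there is a linear map $f_*\colon M(Y)\to M(Y')$ with $f_*b_Y(x,y)=b_{Y'}(fx,fy)$ for all vertices $x,y$. It is equivariant if $f$ is. Cubical maps, projections to convex subcomplexes, and composites of wall maps are wall maps.

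\subsection{Hyperbolic groups}
In a hyperbolic group, every infinite subgroup has an element of infinite order, and every such element lies in a unique maximal virtually cyclic subgroup. An infinite subgroup that is not virtually cyclic contains infinitely many elements of infinite order, no two of which have conjugate non-trivial powers \cite[Lemma 3.8]{Ol93}. We need three deeper results. The first is a special case of \cite[Theorem 1.1]{Osin}.

\begin{thm}\label{thm:dehn}
Let $\Delta$ be a hyperbolic group and $E$ an infinite maximal virtually cyclic subgroup. Let $\langle z\rangle$ be an infinite normal subgroup of $E$, and let $X\subseteq\Delta\sm\{1\}$ be finite. For all large $n$, the normal closure $K$ of $z^n$ satisfies $K\cap E=\langle z^n\rangle$ and $K\cap X=\varnothing$, and $\Delta/K$ is hyperbolic.
\end{thm}

\begin{thm}[Agol \cite{Agol}, Haglund--Wise \cite{HW}]\label{thm:agol}
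Let a hyperbolic group $\Delta$ act geometrically on a CAT(0) cube complex $Y$. There is a torsion-free normal subgroup $N$ of finite index such that $N\backslash Y$ has embedded two-sided hyperplanes and admits a local isometry to the Salvetti complex of a finitely generated right-angled Artin group $A$. The induced map embeds $N$ as a retract of a finite index subgroup of $A$.
\end{thm}

Such a group $\Delta$ is residually finite and virtually has a finite classifying space. It is also good in the sense of Serre \cite[Theorem 9]{KW}. Hence the following theorem applies to it.

\begin{thm}[Boggi--Zalesskii {\cite[Theorem A]{BZ}}]\label{thm:bz}
Let $\Delta$ be a residually finite good group with a finite index subgroup that has a finite classifying space, and let $q$ be a prime. Every finite $q$-subgroup of the profinite completion $\widehat\Delta$ is conjugate into $\Delta$. If $F\le\Delta$ is a finite $q$-subgroup, then $N_{\widehat\Delta}(F)$ is the closure of $N_\Delta(F)$.
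\end{thm}

We also use Higman's theorem \cite{Higman} that $F/[N,N]$ is torsion-free whenever $F$ is free and $N\lhd F$.

\subsection{Frames}
We have to control normalisers of finite subgroups as well as the finite subgroups themselves. Otherwise, killing a $p$-power of an element could collapse a finite subgroup that it normalises.

\begin{defn}
A group is \emph{$p$-tame} if, for every finite subgroup $F$, both $F$ and $N(F)/C(F)$ are $p$-groups.
\end{defn}

Torsion-free groups are $p$-tame, and so are subgroups of $p$-tame groups.

A \emph{ruler} for a group $Q$ is a graph $Z$ that is a disjoint union of finitely many (and at least one) bi-infinite lines, together with an action of $Q$ with finite kernel. A group with a ruler is virtually soluble, hence amenable. We identify $Z$ with its vertex set. A \emph{base vector} is a sum in $\FF_p[Z]$ of one vertex from each line, and $I_Z\le\FF_p[Z]$ consists of the vectors whose coefficients add up to zero on each line.

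A finite subset $P\subseteq Z$ is \emph{full} if it meets every line. Its \emph{width} $\wdt(P)$ is the largest diameter of its intersection with a line. For full sets and any $D$ we have
\begin{gather}
\wdt(P\cup P'')\le\wdt(P\cup P')+\wdt(P'\cup P''),\label{eq:triangle}\\
\{q\in Q: \wdt(P\cup qP')\le D\}\ \text{ is finite.}\label{eq:proper}
\end{gather}

\begin{defn}\label{def:frame}
A \emph{frame} of a group $\Gamma$ consists of
\begin{enumerate}
\item an epimorphism $\pi$ from $\Gamma$ to a non-trivial $p$-tame group $Q$ with a ruler $Z$ and a base vector $v$;
\item a $Q$-set $\Omega$ with finite stabilisers and an equivariant linear map $\partial\colon\FF_p[\Omega]\to I_Z$;
\item a cocycle $c\colon\Gamma\to\FF_p[\Omega]$ with $\partial c(g)=\pi(g)v-v$ for all $g\in\Gamma$.
\end{enumerate}
We refer to the frame by the homomorphism $\Phi=(c,\pi)\colon\Gamma\to\FF_p[\Omega]\rtimes Q$.
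\end{defn}

If $\pi$ is non-trivial but not onto, we may replace $Q$ by its image. If $\Gamma$ is finitely generated, we may assume that $\Omega$ has finitely many orbits. Every finite subgroup of $\FF_p[\Omega]\rtimes Q$ is a $p$-group. A frame descends to the quotient of $\Gamma$ by any normal subgroup contained in $\ker\Phi$.

\begin{rem}\label{rem:push}
Let $\Delta$ act on $\Omega$ with finite stabilisers and let $K\lhd\Delta$. Then $\Delta/K$ acts on $K\backslash\Omega$ with finite stabilisers, and there is a natural homomorphism $\FF_p[\Omega]\rtimes\Delta\to\FF_p[K\backslash\Omega]\rtimes\Delta/K$. Every equivariant linear map from $\FF_p[\Omega]$ to a $\Delta/K$-module factors through $\FF_p[K\backslash\Omega]$.
\end{rem}

\section{Finite $p$-quotients of graph products}\label{sec:finite}

Let $L$ be a simplicial graph with vertex set $\Omega$, and let
\[W=\langle\,\Omega\mid \alpha^p=1,\ \alpha\beta=\beta\alpha\text{ for adjacent }\alpha,\beta\,\rangle .\]
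For $\sigma\subseteq\Omega$ let $W_\sigma=\langle\sigma\rangle$, and let $\rho_\sigma\colon W\to W_\sigma$ be the retraction that kills the other generators. We write $\sigma\sm i$ for $\sigma\sm\{i\}$. Our aim is a compatible family of finite $p$-quotients of the groups $W_\sigma$, for finite $\sigma$, in which cosets form no squares except those forced by $L$.

We define normal subgroups $V_\sigma\lhd W_\sigma$ of finite $p$-power index by induction on $|\sigma|$. If $|\sigma|\le1$, put $V_\sigma=1$. Otherwise let
\[J_\sigma=\{w\in W_\sigma:\rho_{\sigma\sm i}(w)\in V_{\sigma\sm i}\text{ for all }i\in\sigma\}.\]
Let $(i,j)$ be an ordered pair of distinct non-adjacent elements of $\sigma$. A function $\chi\colon W_\sigma\to\FF_p$ is an \emph{$(i,j)$-test function} if
\begin{itemize}
\item $\chi(g)$ depends only on the cosets $\rho_{\sigma\sm i}(g)V_{\sigma\sm i}$ and $\rho_{\sigma\sm j}(g)V_{\sigma\sm j}$, and
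\item $\chi(gl)=\chi(g)$ for all $g\in W_\sigma$ and $l\in\sigma\sm\{i,j\}$.
\end{itemize}
For a positive word $w=l_1\cdots l_n$ over $\sigma$ put
\[\kappa_\chi(w)=\sum_{t\,:\,l_t=i}\big(\chi(l_1\cdots l_t)-\chi(l_1\cdots l_{t-1})\big).\]
This depends only on the element of $W_\sigma$ that $w$ represents. Indeed, a subword $i^p$ contributes a telescoping sum equal to zero. Exchanging $i$ with an adjacent letter $l$ changes nothing, because $l\notin\{i,j\}$. The other relations do not involve $i$.

Left translates of test functions are test functions, and $\kappa_\chi(ww')=\kappa_\chi(w)+\kappa_{\chi(w\,\cdot)}(w')$. It follows that the maps $\kappa_\chi$ restrict to homomorphisms $J_\sigma\to\FF_p$, and that these are permuted under conjugation by $W_\sigma$. There are finitely many of them, over all pairs $(i,j)$. We let $V_\sigma\le J_\sigma$ be their common kernel, and we put $G_\sigma=W_\sigma/V_\sigma$. This is a finite $p$-group. No choices were made, so automorphisms of $L$ permute the subgroups $V_\sigma$.

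\begin{lem}\label{lem:retract}
If $\tau\subseteq\sigma$, then $\rho_\tau(V_\sigma)\le V_\tau\le V_\sigma$. Hence $G_\tau$ embeds in $G_\sigma$, and $\rho_\tau$ induces a retraction $G_\sigma\to G_\tau$.
\end{lem}
\begin{proof}
We induct on $|\sigma|$. The first inclusion follows from the definition of $J_\sigma$. For the second, we may assume that $|\tau|\ge2$. Let $w\in V_\tau$. For $i\in\sigma$ we have $\rho_{\sigma\sm i}(w)=\rho_{\tau\sm i}(w)\in V_{\tau\sm i}\le V_{\sigma\sm i}$, so $w\in J_\sigma$.

Let $\chi$ be an $(i,j)$-test function on $W_\sigma$, and write $w$ as a word over $\tau$. If $i\notin\tau$, the sum defining $\kappa_\chi(w)$ is empty. If $j\notin\tau$, only the letters $i$ change the value of $\chi$, so $\kappa_\chi(w)=\chi(w)-\chi(1)=0$. If $i,j\in\tau$, then $\chi$ restricts to a test function on $W_\tau$, because $V_{\tau\sm i}\le V_{\sigma\sm i}$ and $V_{\tau\sm j}\le V_{\sigma\sm j}$. So again $\kappa_\chi(w)=0$.
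\end{proof}

A \emph{standard coset} in $G_\sigma$ is a left coset of some $G_\tau$ with $\tau\subseteq\sigma$. It has \emph{type $i$} if $\tau=\sigma\sm i$.

\begin{lem}\label{lem:helly}
If a standard coset $C$ meets $G_\tau$, then $\rho_\tau(C)=C\cap G_\tau$, and this set is a standard coset. Any family of pairwise intersecting standard cosets has a common element.
\end{lem}
\begin{proof}
Write $C=gG_{\tau'}$ with $g\in G_\tau$. Then $\rho_\tau(C)=gG_{\tau\cap\tau'}\subseteq C\cap G_\tau\subseteq\rho_\tau(C)$. For the second claim, translate the family so that one member is $G_\tau$. The intersections of the other members with $G_\tau$ are their images under $\rho_\tau$, so they still meet pairwise. Now induct on the size of the family.
\end{proof}

\begin{lem}\label{lem:square}
Let $C_1,C_2,C_3,C_4\subseteq G_\sigma$ be standard cosets of types $i,j,i',j'$. Suppose that cyclically consecutive ones meet and that $C_1\cap C_3=C_2\cap C_4=\varnothing$. Then $i$ and $j$ are adjacent in $L$.
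\end{lem}
\begin{proof}
After a translation, $C_1=G_{\sigma\sm i}$ and $C_2=G_{\sigma\sm j}$. These differ, since only one of them meets $C_3$, so $i\ne j$. Suppose that $i$ and $j$ are not adjacent. Define $\chi(g)=1$ if $\rho_{\sigma\sm i}(g)$ and $\rho_{\sigma\sm j}(g)$ both lie in $G_{\sigma\sm\{i,j\}}=C_1\cap C_2$, and $\chi(g)=0$ otherwise. This gives an $(i,j)$-test function. By Lemma \ref{lem:helly}, $\rho_{\sigma\sm j}(C_3)=C_3\cap C_2$, which misses $C_1$. So $\chi$ vanishes on $C_3$. In the same way, using $\rho_{\sigma\sm i}$, it vanishes on $C_4$.

Choose $x\in C_2\cap C_3$, $y\in C_3\cap C_4$ and $z\in C_4\cap C_1$. Represent $x$, $x^{-1}y$, $y^{-1}z$ and $z^{-1}$ by positive words $w_2,w_3,w_4,w_1$ that omit the letters $j,i',j',i$ respectively. Then $w=w_2w_3w_4w_1$ lies in $V_\sigma$. The subword $w_2$ contributes $\chi(x)-\chi(1)=-1$ to $\kappa_\chi(w)$. The subwords $w_3$ and $w_4$ contribute nothing, because the prefixes involved lie in $C_3$ and $C_4$. The subword $w_1$ has no letter $i$. Thus $\kappa_\chi(w)=-1$, a contradiction.
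\end{proof}

\section{From frames to hyperbolic groups}\label{sec:hyp}

The main result of this section trades the ruler of a frame for a hyperbolic cube complex, and makes a given subgroup finite in the process.

\begin{thm}\label{thm:hyp}
Let $\Gamma$ be a finitely presented group with a frame $\Phi=(c,\pi)$. Let $H\le\Gamma$ be finitely generated with $\pi(H)$ finite, and let $u\in\Gamma$. Then there exist
\begin{itemize}
\item a $p$-tame hyperbolic group $\Delta$ acting geometrically on a CAT(0) cube complex $Y$ with a base vertex $o$,
\item a $\Delta$-set $\Omega_1$ with finite stabilisers and an equivariant linear map $\theta\colon\FF_p[\Omega_1]\to M(Y)$, and
\item a homomorphism $\Psi=(c_1,\varphi)\colon\Gamma\to\FF_p[\Omega_1]\rtimes\Delta$ with $\varphi$ non-trivial,
\end{itemize}
such that the following hold.
\begin{enumerate}
\item $\theta c_1(g)=b_Y(o,\varphi(g)o)$ for all $g\in\Gamma$.
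\item $\Psi(H)$ is finite.
\item Either $\varphi(u)$ has finite order, or no non-trivial power of it stabilises a hyperplane.
\end{enumerate}
\end{thm}

\noindent\textbf{Notation.} We keep the notation of Definition \ref{def:frame}, and assume that $\Omega$ has finitely many orbits. Since stabilisers are finite, we can choose full sets $\sh(\alpha)\supseteq\supp\partial\alpha$ for $\alpha\in\Omega$, with $\sh(q\alpha)=q\sh(\alpha)$ for $q\in Q$. For an integer $D\ge\max_\alpha\wdt(\sh(\alpha))$, let $L_D$ be the graph on $\Omega$ in which distinct $\alpha,\beta$ are adjacent when $\wdt(\sh(\alpha)\cup\sh(\beta))\le D$.

By \eqref{eq:proper}, $L_D$ is locally finite, so it has finitely many $Q$-orbits of cliques. We count the empty set as a clique. Every finite subset of $\Omega$ is a clique of $L_D$ for large $D$. By \eqref{eq:triangle}, the set $\lk_D(\alpha)$ of neighbours of $\alpha$ in $L_D$ is a clique of $L_{2D}$.

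\subsection{An ambient hyperbolic complex}
Let $W$ be the graph product associated with $L_R$. For large $R$, the frame $\Phi$ lifts to a homomorphism $\Gamma\to W\rtimes Q$. To see this, lift the images of the generators. Each of the finitely many relators becomes a word over $\Omega$ that is trivial in $\FF_p[\Omega]$, and it is trivial in $W$ as soon as its letters form a clique. Fix such an $R$ and such a lift, and let $V_\sigma$ and $G_\sigma$ be the groups of Section \ref{sec:finite} for $L=L_R$.

For $D\ge 2R$ let $\Lambda^D$ be the quotient of $W$ by the normal closure of the subgroups $V_\sigma$, where $\sigma$ runs over the cliques of $L_D$. By Lemma \ref{lem:retract}, each $\rho_\sigma$ induces a retraction of $\Lambda^D$ onto a copy of $G_\sigma$. The group $\Lambda^D$ is the direct limit of these finite subgroups. It still maps onto $\FF_p[\Omega]$, and $Q$ acts on it.

Let $Y^D$ be the cube complex whose vertices are the cosets $gG_\sigma$, for $g\in\Lambda^D$ and cliques $\sigma$ of $L_D$, and whose cubes are the intervals $[gG_\tau,gG_\sigma]$ with $\tau\subseteq\sigma$. The group $\Lambda^D\rtimes Q$ acts on it by $(w,q)\,gG_\sigma=w\,q(g)G_{q\sigma}$. Let $o$ be the vertex $G_\varnothing=\{1\}$. We say that the edge from $gG_\sigma$ to $gG_{\sigma\cup\{\alpha\}}$ goes \emph{up} and has \emph{colour} $\alpha$. Parallel edges have the same colour and direction. Thus each hyperplane has a colour, an upper halfspace and a lower halfspace.

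\begin{prop}\label{prop:ambient}
The complex $Y^D$ is CAT(0) and hyperbolic.
\end{prop}
\begin{proof}
The complex is the development of a simple complex of groups over a cone, taken with respect to the direct limit. So it is simply connected \cite[Proposition II.12.20]{BH}.

The edges going up from the vertex $G_\sigma$ correspond to the $\alpha\notin\sigma$ for which $\sigma\cup\{\alpha\}$ is a clique. The edges going down correspond to the standard cosets in $G_\sigma$ of type $i$, for $i\in\sigma$. A set of these edges spans a cube precisely when the upward colours form a clique and the downward cosets have a common element. By Lemma \ref{lem:helly} the link is flag, so $Y^D$ is CAT(0). Note that an upward and a downward edge always span a square.

By Theorem \ref{thm:grid}, it remains to rule out a $(5,3)$-grid $h_1,\dots,h_5$, $k_1,k_2,k_3$. A hyperplane that separates two of the $h_a$ crosses every $k_b$, and vice versa. By inserting such hyperplanes and then discarding outer ones, we may assume that consecutive hyperplanes in each sequence have intersecting carriers. At a common vertex of two such carriers, the two dual edges do not span a square. Hence they both go down or both go up, and we call the pair a \emph{peak} or a \emph{valley} accordingly. The region between the two hyperplanes is on the upper side of both in the first case and on the lower side of both in the second. So peaks and valleys alternate along each sequence.

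Choose a peak $(k,k')$ in the second sequence, and let $j$ be the colour of $k$. If $(h,h')$ is a peak in the first sequence, the four carriers have a common vertex. The four dual edges go down from it, and they correspond to cosets as in Lemma \ref{lem:square}. Hence the colours of $h$ and $h'$ both lie in $\lk_R(j)$.

The first sequence has a valley between two peaks. The colours $\alpha,\beta$ of this valley therefore lie in $\lk_R(j)$. They are distinct, being the colours of two upward edges at one vertex, so they are adjacent in $L_D$. But then these two edges span a square, a contradiction.
\end{proof}

\begin{lem}\label{lem:hypstab}
The stabiliser in $\Lambda^D\rtimes Q$ of a hyperplane of $Y^D$ has finite image in $\Lambda^{2D}\rtimes Q$, and hence in $Q$.
\end{lem}
\begin{proof}
The coset $g\langle\lk_D(\alpha)\rangle$ associated with an edge $[gG_\sigma,gG_{\sigma\cup\{\alpha\}}]$ does not change when we pass to the opposite edge of a square. Every hyperplane is a translate of one that is dual to an edge $[o,G_{\{\alpha\}}]$, and the stabiliser of the latter lies in $\langle\lk_D(\alpha)\rangle\rtimes Q_\alpha$. Since $\lk_D(\alpha)$ is a clique of $L_{2D}$, this group has finite image.
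\end{proof}

\subsection{A convex core}
The action on $Y^D$ is not proper, because $Q$ fixes $o$. We now use $\partial$ to cut out a part on which a subgroup acts geometrically. Regard $\partial$ as a homomorphism $\Lambda^D\to I_Z$, and put
\[\Delta^*=\{(w,q)\in\Lambda^D\rtimes Q:\partial w=qv-v\},\qquad s(g)=v+\partial g\quad(g\in\Lambda^D).\]
The subgroup $\Delta^*$ contains the image of $\Gamma$, so it maps onto $Q$. For $(w,q)\in\Delta^*$ we have $s(w\,q(g))=q\,s(g)$. The coefficients of $s(g)$ add up to $1$ on each line, so \emph{the support of $s(g)$ is full}. For a vertex $x=gG_\sigma$ put
\[\Sigma(x)=\supp s(g)\cup\bigcup_{\alpha\in\sigma}\sh(\alpha).\]
This full set does not depend on the representative $g$. It grows along upward edges, and $\Sigma$ is $\Delta^*$-equivariant. Call $x$ \emph{narrow} if $\wdt(\Sigma(x))\le D$. The vertex $o$ is narrow. Let $Y_D$ be the component of $o$ in the subcomplex spanned by the narrow vertices, and let $\Delta_D$ be the stabiliser of $Y_D$ in $\Delta^*$.

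\begin{prop}\label{prop:core}
The subcomplex $Y_D$ is convex, and $\Delta_D$ acts on it geometrically. The group $\Delta_D$ is hyperbolic and $p$-tame. For large $D$ it contains the image of $\Gamma$.
\end{prop}
\begin{proof}
Let $x$ be narrow, and consider a cube at $x$ whose edges at $x$ all end in narrow vertices. If $y$ is its top vertex, then $\Sigma(y)$ is the union of $\Sigma(x)$ and the sets $\sh(\alpha)$, where $\alpha$ runs over the colours of the upward edges at $x$. Any two points of $\Sigma(y)$ lie in one of the sets $\Sigma(x)$, $\Sigma(x)\cup\sh(\alpha)$ or $\sh(\alpha)\cup\sh(\beta)$, all of which have width at most $D$. So $y$ is narrow, and hence so is every vertex of the cube. Thus $Y_D$ is locally convex, and therefore convex.

By \eqref{eq:proper}, only finitely many upward edges at $x$ end in narrow vertices, so $Y_D$ is locally finite. The stabiliser of $x$ in $\Delta^*$ preserves $\Sigma(x)$, so it has finite image in $Q$. It meets $\Lambda^D$ in a finite group. Hence the action is proper.

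The top vertex of an edge is a coset $gG_\sigma$ with $\sigma\ne\varnothing$. Up to the action of $\Delta^*$ there are finitely many choices for $\sigma$. For each of them, narrowness leaves finitely many choices for $s(g)$. If $s(g)=s(g')$, then $g'g^{-1}\in\Delta^*$. So these vertices fall into finitely many $\Delta^*$-orbits. An element of $\Delta^*$ that takes one vertex of $Y_D$ to another lies in $\Delta_D$, so the action is cocompact. By Proposition \ref{prop:ambient}, $\Delta_D$ is hyperbolic.

Let $F\le\Delta_D$ be finite and put $F_0=F\cap\Lambda^D$. If $F_0=1$, then $F$ embeds in $Q$, and the conditions on $F$ and $N(F)/C(F)$ are inherited from $Q$.

Suppose that $F_0\ne1$. It stabilises a cube of $Y^D$ and so fixes its top vertex. Hence it is conjugate in $\Lambda^D$ into some $G_\sigma$. If it is also conjugate into $G_\tau$, then applying $\rho_\sigma$ shows that it is conjugate into $G_{\sigma\cap\tau}$. There is therefore a least such clique $\sigma$, and it is non-empty. Consequently $N(F)\le\Lambda^D\rtimes Q_\sigma$, where the setwise stabiliser $Q_\sigma$ is finite. The retraction $\rho_\sigma$ extends to a homomorphism from $\Lambda^D\rtimes Q_\sigma$ to the finite $p$-group $G_\sigma\rtimes Q_\sigma$, and this is injective on $F$. So $F$ and $N(F)/C(F)$ are $p$-groups.

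Finally, let a generator of $\Gamma$ map to $(\alpha_1\cdots\alpha_n,q)\in W\rtimes Q$. It takes $o$ to the end of the path through the vertices $o$, $G_{\{\alpha_1\}}$, $\alpha_1o$, $\alpha_1G_{\{\alpha_2\}}$, $\alpha_1\alpha_2o,\dots$ The values of $\Sigma$ along this path do not depend on $D$. So the path lies in $Y_D$ once $D$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
The group $H\cap\ker\pi$ is finitely generated. Its image in $W$ therefore lies in $W_\sigma$ for some finite $\sigma$, which is a clique of $L_D$ for large $D$. So for large $D$ the image of $H$ in $\Lambda^D\rtimes Q$ is finite. If $\pi(u)$ has finite order, the same holds for $\langle u\rangle$. Fix $D$ so large that these statements hold and that $\Gamma$ maps into $\Delta:=\Delta_{2D}$. Let $\varphi\colon\Gamma\to\Delta$ be this map, and put $Y=Y_{2D}$. Then $\varphi$ is non-trivial because $\pi$ is, and (iii) follows from Lemma \ref{lem:hypstab}.

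The upper halfspaces identify $M(Y^D)$ with $\FF_p[\mathcal H]$, where $\mathcal H$ is the set of hyperplanes of $Y^D$. Let $K$ be the kernel of $\Lambda^D\to\Lambda^{2D}$, and put $\Omega_1=K\backslash\mathcal H$. By Lemma \ref{lem:hypstab}, $\Lambda^{2D}\rtimes Q$ acts on $\Omega_1$ with finite stabilisers, and so does $\Delta$. Let $c_1(g)$ be the image of $b_{Y^D}(o,go)$ in $\FF_p[\Omega_1]$.

The natural cubical map $Y^D\to Y^{2D}$ induces a linear map $M(Y^D)\to M(Y^{2D})$ that factors through $\FF_p[\Omega_1]$. Composing with the map induced by the projection $Y^{2D}\to Y$ gives a $\Delta$-equivariant map $\theta$ satisfying (i). Since $\Psi=(c_1,\varphi)$ factors through the image of $\Gamma$ in $\Lambda^D\rtimes Q$, (ii) holds.
\end{proof}

\section{Killing a power of an element}\label{sec:kill}

We next pass to a quotient in which $u$ has finite order. The exponent has to be a power of $p$, and the hyperplanes of the new complex have to be assembled from those of the old one.

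\begin{thm}\label{thm:kill}
Let $\Delta$ be a $p$-tame hyperbolic group acting geometrically on a CAT(0) cube complex $Y$, and let $\gamma\in\Delta\sm\{1\}$. Let $u\in\Delta$ be an element of infinite order, no non-trivial power of which stabilises a hyperplane. Then $\Delta$ has a $p$-tame hyperbolic quotient $\overline\Delta$ in which $\gamma$ survives and $u$ has finite order, and which acts geometrically on a CAT(0) cube complex $\overline Y$ admitting an equivariant wall map $Y\to\overline Y$.
\end{thm}

We first replace $Y$ by a complex in which $u$ fixes a vertex, and then divide by the normal closure of a power.

\subsection{Axes}
Let $E$ be the maximal virtually cyclic subgroup containing $u$, and let $E_0$ be its largest finite normal subgroup. Then $E/E_0$ is infinite cyclic or infinite dihedral, and the latter can happen only if $p=2$. Let $t\in E$ map to a generator of the translation subgroup of $E/E_0$.

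As $\Delta$ is $p$-tame, some $t^{p^a}$ centralises the $p$-group $E_0$. Its conjugates in $E$ lie in $t^{\pm p^a}E_0$. Hence, if $z=t^{p^j}$ with $j$ large, every element of $E$ conjugates $z$ to $z^{\pm1}$. For every power $n$ of $p$, the quotient $E/\langle z^n\rangle$ is a finite $p$-group.

Since $E$ is quasiconvex, it acts cocompactly on a convex subcomplex $A\subseteq Y$ \cite[Theorem H]{Haglund}. The stabiliser of $A$ is $E$. We call the translates of $A$ \emph{axes}, and we fix a vertex $o\in A$.

\begin{lem}\label{lem:B}
There is a constant $B$ such that at most $B$ hyperplanes cross both $A$ and $C$, whenever $C$ is an axis other than $A$ or the carrier of a hyperplane.
\end{lem}
\begin{proof}
It suffices to bound the diameter of the projection of $C$ to $A$. If this diameter is large, then by hyperbolicity $C$ comes within a fixed distance of $z^no$ for many values of $n$. A ball about $o$ meets only finitely many axes and carriers. So a non-trivial power of $z$ stabilises the axis or the hyperplane in question. For an axis $gA$ this forces $g\in E$, and for a hyperplane it is excluded by hypothesis.
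\end{proof}

In particular, $N(h)\cap A$ has diameter at most $B$ for every hyperplane $h$. Each of the two ends of $A$ therefore lies on one side of $h$. Increase $j$ so that every non-trivial power of $z$ moves each vertex of $A$ by more than $B$. If $h$ crosses $A$, the carriers of the hyperplanes $z^nh$ are then pairwise disjoint, since two that meet would meet inside $A$.

A halfspace $\fh$ is \emph{transverse} to an axis $A'=gA$ if it contains exactly one of its ends. In that case exactly one of the elements $gz^{\pm1}g^{-1}$, say $z'$, satisfies $z'\fh\subsetneq\fh$. Fix a large integer $m>8B+2$. The \emph{partner} of $\fh$ along $A'$ is the halfspace $(z')^m\fh^*$, and we put
\[S(\fh,A')=\{(z')^n\hat\fh:0<n<m\}.\]
Being partners along $A'$ is a symmetric relation. The $m-1$ hyperplanes in $S(\fh,A')$ cross $A'$ and separate the carriers of the two partners.

\subsection{New walls}
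Form the graph whose vertices are the halfspaces of $Y$, with an edge labelled $A'$ between each pair of partners along $A'$. Consider a path $\fh_0,\dots,\fh_n$ in this graph without backtracking, where $n\ge1$. Its labels $A_1,\dots,A_n$ satisfy $A_l\ne A_{l+1}$. Write $N_l=N(\hat\fh_l)$ and $S_l=S(\fh_{l-1},A_l)$, and consider the connected subcomplexes
\[P_l^-=N_0\cup A_1\cup\dots\cup A_{l-1}\cup N_{l-1},\qquad P_l^+=N_l\cup A_{l+1}\cup\dots\cup A_n\cup N_n.\]

\begin{lem}\label{lem:path}
At most $3B$ hyperplanes cross both $A_l$ and $P_l^+$, and likewise for $P_l^-$. Hence all but at most $6B$ members of $S_l$ separate $P_l^-$ from $P_l^+$. Moreover, $N_n\subseteq\fh_0$.
\end{lem}
\begin{proof}
We use downward induction on $l$, the case $l=n$ being Lemma \ref{lem:B}. If $l<n$, then since $m-1>4B$, some $k\in S_{l+1}$ crosses neither $A_l$ nor $P_{l+1}^+$. It therefore separates these two sets. A hyperplane that crosses $P_l^+$ crosses $N_l$, $A_{l+1}$ or $P_{l+1}^+$. If it crosses both $P_{l+1}^+$ and $A_l$, then it crosses $N(k)$. Lemma \ref{lem:B} now gives the bound $3B$. Reversing the path gives the bound for $P_l^-$.

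Finally, take a member of $S_1$ that does not cross $P_1^+$. Its halfspace containing $P_1^+$ lies in $\fh_0$.
\end{proof}

Let $\cT$ be a component of the graph. By Lemma \ref{lem:path}, distinct $\fh,\fk\in\cT$ satisfy $N(\hat\fk)\subseteq\fh$, so their complements are disjoint. The \emph{wall} of $\cT$ is the partition of the vertex set of $Y$ into $\bigcap_{\fh\in\cT}\fh$ and its complement. We call the hyperplanes $\hat\fh$, for $\fh\in\cT$, the hyperplanes of this wall. The wall separates two vertices if and only if exactly one of its hyperplanes does. Each hyperplane belongs to at most two walls.

Let $Y'$ be the CAT(0) cube complex dual to this $\Delta$-invariant set of walls \cite{CN}. Its hyperplanes correspond to the walls, and there is a natural equivariant map $f$ from the vertices of $Y$ to those of $Y'$. The walls that separate the ends of an edge, and the sides on which these ends lie, depend only on the halfspace that the edge enters. So $f$ is a wall map.

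\begin{lem}\label{lem:cocompact}
If $m$ is large enough, then $Y'$ is finite-dimensional and $\Delta$ acts on it cocompactly.
\end{lem}
\begin{proof}
We follow Sageev's argument \cite{Sageev}. There are finitely many orbits of pairs of partners. So there is an $r$ such that, for each component $\cT$, the $r$-neighbourhood $N_\cT$ of the union of the carriers of its hyperplanes is connected.

These sets are uniformly quasiconvex. Indeed, in the notation above, let $x\in N_0$ and $y\in N_n$. By Lemma \ref{lem:path}, their projections to $A_l$ are at least $m-1-6B$ apart, and lie within $3B$ of $N_{l-1}\cap A_l$ and $N_l\cap A_l$ respectively. If $m$ is large compared with the hyperbolicity constant, a geodesic from $x$ to $y$ passes close to these projections, for every $l$. It is therefore covered by segments, each of which has both ends within a bounded distance of a single carrier $N_l$. The claim follows from the convexity of carriers.

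If $N_\cT$ and $N_{\cT'}$ are disjoint, then each of them lies on one side of the other wall, and the two walls do not cross. In a hyperbolic graph, a finite family of pairwise intersecting uniformly quasiconvex sets is met by a single ball of bounded radius. (Take the member farthest from a base point, and centre the ball at its nearest point.) A ball meets only finitely many sets $N_\cT$. So families of pairwise crossing walls have bounded size and fall into finitely many orbits. The same then holds for the maximal cubes of $Y'$.
\end{proof}

\begin{lem}\label{lem:orbits}
\begin{enumerate}
\item The element $z$ has bounded orbits in $Y'$.
\item No non-trivial power of $z$ stabilises a wall.
\item An element $g$ of infinite order that is not conjugate into $E$ has unbounded orbits in $Y'$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The hyperplanes that separate $o$ from $z^no$ cross $A$, so they lie in a fixed finite set of $\langle z\rangle$-orbits. Consider one such orbit $\{z^ih\}$. If $h$ does not separate the ends of $A$, then one side of $h$ meets $A$ in a bounded set, and only boundedly many $z^ih$ separate $o$ from $z^no$. If $h$ does separate the ends, the relevant exponents $i$ form an interval. For all but $2m$ of them, both $z^{i-m}h$ and $z^{i+m}h$ also separate $o$ from $z^no$, and then no wall containing $z^ih$ does. So the number of walls separating $o$ from $z^no$ is bounded independently of $n$.

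(ii) Suppose that $z^i$, with $i\ne0$, stabilises a wall. Let $h$ be one of its hyperplanes and put $d=d(N(h),A)$. The distance from $N(h)$ to $N(z^{in}h)$ tends to infinity with $n$, as one sees by projecting to $A$. Hence so does the length of the path joining the corresponding halfspaces. At most $2d$ of the hyperplanes that separate these two carriers fail to cross $A$.

The members of $S_l$ that separate $P_l^-$ from $P_l^+$ are different for different $l$. So, for all but $2d$ values of $l$, more than $B$ hyperplanes cross both $A_l$ and $A$, which gives $A_l=A$. On a long path this happens for two consecutive values of $l$, a contradiction.

(iii) Let $\ell$ be an oriented bi-infinite geodesic of $Y$ at finite Hausdorff distance from $\langle g\rangle o$. It shares no limit point with any axis, so only finitely many hyperplanes cross both $\ell$ and a given axis. Call a halfspace \emph{forward} if $\ell$ enters it. Call a forward halfspace $\fh$ \emph{lonely} if $\hat\fh$ is the only hyperplane of its component that crosses $\ell$. We claim that every forward halfspace contains a lonely one. Granting this, $\ell$ crosses infinitely many walls exactly once. Then $f(\ell)$ is unbounded, and so is the orbit of $g$.

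If a forward halfspace $\fh$ is not lonely, then by Lemma \ref{lem:path} there is an axis $A_1$ such that at least $m-1-6B$ members of $S(\fh,A_1)$ cross $\ell$. Let $z'$ be the translation used to define $S(\fh,A_1)$. Let $n$ be maximal such that $(z')^n\hat\fh$ crosses $\ell$, and put $\fk=(z')^{n-B-1}\fh$. Then $\fk\subseteq\fh$ is forward, and exactly $B+1$ members of $S(\fk,A_1)$ cross $\ell$.

Suppose that $\fk$ is not lonely. Then at least $m-1-6B>B+1$ members of $S(\fk,A_2)$ cross $\ell$, for some axis $A_2$, and so $A_2\ne A_1$. By Lemma \ref{lem:B}, some $a\in S(\fk,A_1)$ crosses $\ell$ but not $A_2$. Let $a'\in S(\fk,A_2)$ cross $\ell$ but not $A_1$, and let $\fa,\fa'$ be the halfspaces of $a,a'$ that lie in $\fk$. Then:
\begin{itemize}
\item $\fa\cap\fa'$ contains the positive end of $\ell$;
\item $\fa^*\cap(\fa')^*$ contains $\fk^*$;
\item $\fa^*\cap\fa'$ meets $A_2$, since $A_2\subseteq\fa^*$;
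\item $\fa\cap(\fa')^*$ meets $A_1$, since $A_1\subseteq(\fa')^*$.
\end{itemize}
So $a'$ crosses $a$. There are at least $m-1-7B>B$ choices for $a'$, each crossing both $A_2$ and $N(a)$. This contradicts Lemma \ref{lem:B}.
\end{proof}

\subsection{The quotient}

\begin{proof}[Proof of Theorem \ref{thm:kill}]
By parts (ii) and (iii) of Lemma \ref{lem:orbits}, no element of infinite order stabilises a cube of $Y'$ of positive dimension. Such cubes therefore have finite stabilisers. By part (i), $E$ fixes a point $y_0$. For an element of infinite order in $E$, the fixed set is convex and consists of vertices, so it is $\{y_0\}$. Hence every vertex with infinite stabiliser is a translate of $y_0$. By part (iii), all elements of infinite order that fix $y_0$ are conjugate into $E$. So the stabiliser of $y_0$ is virtually cyclic, and it equals $E$.

The group $E$ acts cocompactly and with finite stabilisers on the link of $y_0$, which is therefore locally finite. Using Theorem \ref{thm:dehn}, choose a power $n$ of $p$ so large that the following hold, where $K$ is the normal closure of $z^n$.
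\begin{itemize}
\item The group $\overline\Delta=\Delta/K$ is hyperbolic, $\gamma\notin K$, and $K\cap E=\langle z^n\rangle$.
\item The subgroup $K$ meets every finite cube stabiliser trivially.
\item Non-trivial elements of $\langle z^n\rangle$ move each vertex of the link of $y_0$ a distance at least $4$ in that link.
\item The order of every finite subgroup of $E$ divides $n$.
\end{itemize}
Then $\overline Y=K\backslash Y'$ is a cube complex with flag links. It is simply connected, because $K$ is generated by elements with fixed points \cite{Armstrong}. So it is CAT(0). The group $\overline\Delta$ acts on it cocompactly, and each point stabiliser is isomorphic to $E/\langle z^n\rangle$ or to a finite subgroup of $\Delta$. Thus the action is geometric, and all finite subgroups of $\overline\Delta$ are $p$-groups. The composite $Y\to Y'\to\overline Y$ is an equivariant wall map, and $u$ has finite order in $\overline\Delta$.

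It remains to show that if $g\in\overline\Delta$ normalises a finite subgroup $F$, then it induces an automorphism of $p$-power order. If $F$ fixes only one point of $\overline Y$, then $g$ lies in the stabiliser of this point and we are done. So assume otherwise. Call the images of the translates of $y_0$ \emph{cone points}. Let $x$ be a fixed point of $F$ that is not a cone point, and let $\tilde x\in Y'$ be a lift. The stabiliser of $\tilde x$ maps isomorphically onto that of $x$, and the inverse restricts to a monomorphism $\lambda_x\colon F\to\Delta$. Its conjugacy class does not depend on the lift, and it is locally constant in $x$.

This class also stays the same when $x$ moves past a cone point. We may assume that the cone point is the image of $y_0$. Two nearby fixed points $x,x'$ have lifts near $y_0$, so $\lambda_x$ and $\lambda_{x'}$ take values in $E$ and agree modulo $\langle z^n\rangle$. Hence $\lambda_{x'}(e)=z^{na(e)}\lambda_x(e)$ for $e\in F$, where $a$ is a cocycle from $F$ to $\langle z\rangle\cong\ZZ$. Since $|F|$ divides $n$, the cocycle $na$ is a coboundary. So $\lambda_x$ and $\lambda_{x'}$ are conjugate by a power of $z$.

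The CAT(0) geodesic from $x$ to $gx$ is fixed by $F$, so $\lambda_{gx}$ is conjugate to $\lambda_x$. On the other hand, a lift of $g$ conjugates $\lambda_x$ to the map $e\mapsto\lambda_{gx}(geg^{-1})$. It follows that some $h\in\Delta$ satisfies $\lambda_x(geg^{-1})=h\lambda_x(e)h^{-1}$ for all $e\in F$. As $\Delta$ is $p$-tame, this automorphism has $p$-power order.
\end{proof}

\section{Virtually abelian quotients}\label{sec:abelian}

We now go from a cube complex back to a ruler.

\begin{thm}\label{thm:abelian}
Let $\Delta$ be an infinite $p$-tame hyperbolic group acting geometrically on a CAT(0) cube complex $Y$, let $o$ be a vertex, and let $\gamma\in\Delta\sm\{1\}$. Then $\Delta$ has a $p$-tame quotient $Q$ in which $\gamma$ survives and which has a ruler $Z$ with the following property. There are a base vector $v$ and an equivariant linear map $M(Y)\to I_Z$ that sends $b_Y(o,go)$ to $gv-v$ for all $g\in\Delta$.
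\end{thm}

\noindent\textbf{Notation.} Suppose that a group $U$ acts on a CAT(0) cube complex, preserving a co-orientation of each hyperplane. For an orbit $i$ of hyperplanes and a vertex $x$, let $\eta_i(x)\in\ZZ$ be the algebraic intersection number of $i$ with a path from the base vertex $o$ to $x$. The maps $w\mapsto\eta_i(wo)$ are homomorphisms $U\to\ZZ$. We write $U^0$ for their common kernel, so that $U/U^0$ is torsion-free abelian.

\begin{lem}\label{lem:raag}
Let a finitely generated right-angled Artin group $A$ act on the universal cover of its Salvetti complex, and let $V\le A$ be a fully invariant subgroup of finite index. Then $A/V^0$ is torsion-free.
\end{lem}
\begin{proof}
The subgroup $V^0$ is normal in $A$. It suffices to show that if $a\notin V$ and $a^r\in V$ with $r\ge1$, then $a^r\notin V^0$. For a set $X$ of standard generators, let $\rho_X\colon A\to A_X$ be the standard retraction. Choose $X$ minimal with $\rho_X(a)\notin V$, and pick $i\in X$. Put $V_X=V\cap A_X=\rho_X(V)$ and $P=\langle\rho_X(a)\rangle V_X$. By minimality, $\rho_{X\sm i}(P)\le V$.

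The group $A_X$ is an HNN extension of $A_{X\sm i}$ with stable letter $i$. Let $T$ be its Bass--Serre tree. An element of $P$ that fixes a vertex of $T$ has the form $gyg^{-1}$ with $y\in A_{X\sm i}$. Applying $\rho_{X\sm i}$ shows that $y\in V$, so the element lies in $V_X$. Hence $P/V_X$ acts freely on the graph $\Theta=V_X\backslash T$.

The element $\rho_X(a)$ therefore determines an element of the free group $\pi_1(P\backslash T)$ that lies outside the normal subgroup $\pi_1(\Theta)$. By Higman's theorem, its $r$th power is non-trivial in $H_1(\Theta;\ZZ)$. So the loop in $\Theta$ defined by $\rho_X(a^r)$ crosses some edge with non-zero algebraic multiplicity.

The map $g\mapsto\rho_X(g)A_{X\sm i}$ sends the edges labelled $i$ in the Cayley graph of $A$ to edges of $T$, and collapses all other edges. Edges labelled $i$ that are dual to hyperplanes in the same $V$-orbit go to the same oriented edge of $\Theta$. So the multiplicity above is a sum of intersection numbers of $a^r$ with $V$-orbits of hyperplanes. Thus $a^r\notin V^0$.
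\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $N\le A$ be as in Theorem \ref{thm:agol}. Let $U_1\le N$ be a normal subgroup of finite index in $\Delta$. Consider pairs $(F,g)$ in $\Delta/U_1$, where $F$ is a subgroup that meets $N/U_1$ trivially and $g$ normalises $F$. Call such a pair \emph{bad} if $F$ is not a $p$-group or if the order of the automorphism induced by $g$ is not a power of $p$.

Bad pairs map to bad pairs in coarser quotients of this kind. If there were a bad pair for every $U_1$, then by compactness $\widehat\Delta$ would not be $p$-tame. But $\Delta$ is $p$-tame, so Theorem \ref{thm:bz}, applied to every prime, shows that $\widehat\Delta$ is too. We can therefore fix $U_1$ such that there is no bad pair and $\gamma\notin U_1$.

Since $N$ is a virtual retract of $A$, there is a fully invariant subgroup $V\le A$ of finite index with $N\cap V\le U_1$. Let $U$ be the normal core of $N\cap V$ in $\Delta$. Then $U^0$, taken for the action on $Y$, is normal in $\Delta$. Put $Q=\Delta/U^0$. The element $\gamma$ survives in $Q$.

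We claim that $N/U^0$ is torsion-free. The complex $Y$ embeds $N$-equivariantly as a convex subcomplex of the universal cover of the Salvetti complex. A $V$-orbit of hyperplanes meets $Y$ in a union of $U$-orbits, so $U^0\le V^0$. Let $g\in N$ have a non-trivial power in $U^0$. Then so does each of its $\Delta$-conjugates, and by Lemma \ref{lem:raag} all these conjugates lie in $V$. Hence $g\in U$, and therefore $g\in U^0$. This proves the claim.

It follows that every finite subgroup of $Q$ maps injectively to $\Delta/N$. Since $\Delta/U_1$ has no bad pair, $Q$ is $p$-tame.

Let $Z$ consist of one copy $Z_i$ of the line $\ZZ$ for each $U$-orbit $i$ of hyperplanes of $Y$. For $g\in\Delta$, the function $x\mapsto\eta_{gi}(gx)$ equals $\pm\eta_i$ plus a constant. This determines an isometry $Z_i\to Z_{gi}$, and these isometries define an action of $\Delta$ on $Z$. Its kernel meets $U$ in $U^0$, so $Z$ is a ruler for $Q$.

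For a vertex $x$ of $Y$, let $v(x)$ be the base vector formed by the points $\eta_i(x)\in Z_i$. Then $v(gx)=gv(x)$. Distinct hyperplanes in one $U$-orbit do not cross, so $\eta_i$ is constant on each side of the carrier of any hyperplane in the orbit $i$. Hence, for an edge $(x,y)$, the vector $v(y)-v(x)\in I_Z$ depends only on the halfspace that the edge enters. This defines the required linear map, with $v=v(o)$.
\end{proof}

\section{Perfect amenable $p$-groups}\label{sec:limit}

The last three sections combine into a single inductive step.

\begin{prop}\label{prop:step}
Let $\Gamma$ be a finitely presented perfect group with a frame $\Phi=(c,\pi)$. Let $H\le\Gamma$ be finitely generated with $\pi(H)$ finite, and let $u\in\Gamma$. Then $\Gamma$ has a frame $\Phi'$ such that $\Phi'(H)$ is finite and the order of $\Phi'(u)$ is a power of $p$.
\end{prop}
\begin{proof}
Apply Theorem \ref{thm:hyp}, and choose $\gamma\ne1$ in $\varphi(\Gamma)$. If $\varphi(u)$ has infinite order, apply Theorem \ref{thm:kill} to it. Otherwise put $\overline\Delta=\Delta$ and $\overline Y=Y$. The image of $\Gamma$ in $\overline\Delta$ is non-trivial and perfect, so it is not a finite $p$-group. Hence $\overline\Delta$ is infinite.

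Apply Theorem \ref{thm:abelian} to $\overline\Delta$ and $\overline Y$, with the images of $o$ and $\gamma$. We obtain a $p$-tame quotient $Q'=\Delta/K$ in which $\gamma$ survives, with a ruler $Z'$ and a base vector $v'$. The composite
\[\FF_p[\Omega_1]\xrightarrow{\ \theta\ }M(Y)\longrightarrow M(\overline Y)\longrightarrow I_{Z'}\]
is equivariant and sends $c_1(g)$ to $\varphi(g)v'-v'$. By Remark \ref{rem:push}, composing $\Psi$ with the natural map to $\FF_p[K\backslash\Omega_1]\rtimes Q'$ gives a frame $\Phi'$, once $Q'$ is replaced by the image of $\Gamma$.

The group $\Phi'(H)$ is finite because $\Psi(H)$ is. The image of $u$ in $Q'$ has finite order, so $\Phi'(u)$ has finite order, and this order is a power of $p$.
\end{proof}

We also need a group with which to start.

\begin{lem}\label{lem:start}
There is a finitely presented perfect group with a frame.
\end{lem}
\begin{proof}
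We use twice the following observation. If $M\lhd P$ is abelian and $P/M$ is perfect, then $P=P''M$. Hence $P/P''$ is abelian, and $P'$ is a perfect group that maps onto $P/M$.

Let $F$ be a finitely generated free group and $N$ the kernel of an epimorphism from $F$ to the alternating group $A_5$. Let $Q$ be the derived subgroup of $F/[N,N]$. It is non-trivial, perfect, finitely generated and virtually abelian. It is torsion-free by Higman's theorem, so it is $p$-tame. A subgroup $\ZZ^r$ of finite index acts faithfully on $r$ lines through its coordinates, and inducing this action to $Q$ gives a ruler $Z$.

Let $\Omega$ be a free $Q$-set with an equivariant linear surjection $\partial\colon\FF_p[\Omega]\to I_Z$, and let $v$ be a base vector. The group
\[\{(w,q)\in\FF_p[\Omega]\rtimes Q:\partial w=qv-v\}\]
maps onto $Q$. Choose a finitely generated subgroup $P$ of it that still maps onto $Q$. The kernel of $P\to Q$ is elementary abelian and maps onto $P/P'$, so $P/P'$ is finite. Thus $P'$ is finitely generated and perfect, and its inclusion in $\FF_p[\Omega]\rtimes Q$ is a frame.

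Finally, $P'$ is a quotient of a finitely presented perfect group: keep one relation for each generator, expressing it as a product of commutators. The frame pulls back to this group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perfect}]
Let $\Gamma_0$ be the group of Lemma \ref{lem:start}, with a finite generating set $S$. Enumerate its elements as $u_1,u_2,\dots$ Enumerate the epimorphisms from $\Gamma_0$ to members of $\mathcal S$ as $\psi_1,\psi_2,\dots$; this list may be finite or empty. We construct epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$ of finitely presented perfect groups, each of which has a frame.

Suppose that $\Gamma_{n-1}$ has a frame with $\pi\colon\Gamma_{n-1}\to Q$. Since $Q$ is amenable, it has a non-empty finite subset $T$ with $|T\pi(s)\sm T|\le|T|/n$ for all $s\in S$. Choose a lift $\tilde t\in\Gamma_{n-1}$ of each $t\in T$, and put
\[H=\big\langle\,\tilde t\,s\,\tilde r^{\,-1}: t,r\in T,\ s\in S,\ t\pi(s)=r\,\big\rangle\le\ker\pi.\]
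Let $\Phi'$ be the frame given by Proposition \ref{prop:step} for $H$ and $u_n$. Let $\Gamma_n$ be the quotient of $\Gamma_{n-1}$ by the normal closure of the following finitely many elements of $\ker\Phi'$:
\begin{itemize}
\item generators of $H\cap\ker\Phi'$, which has finite index in $H$;
\item the element $u_n^{p^a}$, where $p^a$ is the order of $\Phi'(u_n)$;
\item if $\psi_n$ exists, the image of an element of $\Gamma_0$ that is killed by $\Phi'$ but not by $\psi_n$.
\end{itemize}
An element of the last kind exists because the image of $\Phi'$ is virtually soluble, and so has no infinite simple quotient. The frame $\Phi'$ descends to $\Gamma_n$.

Let $G$ be the direct limit of the groups $\Gamma_n$. It is finitely generated and perfect. It is non-trivial, since otherwise the finite set $S$ would already be killed in some $\Gamma_n$, and groups with a frame are non-trivial. By construction, $G$ is a $p$-group through which no $\psi_n$ factors.

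To see that $G$ is amenable, take $T$ and $H$ from step $n$. The image $\overline H$ of $H$ in $G$ is finite. Let $\mu$ be the average, over $t\in T$, of the uniform probability measures on the cosets $\overline H\tilde t\subseteq G$. If $t\pi(s)=r\in T$, then $\overline H\tilde ts=\overline H\tilde r$. So right translation by any $s\in S$ moves $\mu$ by at most $2/n$ in the $\ell^1$-norm. As $n$ is arbitrary, $G$ satisfies Reiter's condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A group $G$ as in Theorem \ref{thm:perfect} is finitely generated and non-trivial, so it has a simple quotient. This quotient is a finitely generated perfect amenable $p$-group. It is infinite, because non-trivial finite $p$-groups are not perfect. Since $\mathcal S$ was an arbitrary countable family, and since $G$ is always a quotient of the same group $\Gamma_0$, there are uncountably many $N\lhd\Gamma_0$ for which $\Gamma_0/N$ is an infinite simple amenable $p$-group.

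Being infinite, simple, amenable, or a $p$-group is in each case a Borel condition on $N$, viewed as a point of $\{0,1\}^{\Gamma_0}$. An uncountable Borel set has the cardinality of the continuum. Each isomorphism type arises from only countably many $N$, so the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves and J.~Manning, \emph{Doc. Math.} 18 (2013), 1045--1087.

\bibitem{Armstrong} M.~A.~Armstrong, On the fundamental group of an orbit space, \emph{Proc. Cambridge Philos. Soc.} 61 (1965), 639--646.

\bibitem{ABJLMS} G.~Arzhantseva, M.~R.~Bridson, T.~Januszkiewicz, I.~J.~Leary, A.~Minasyan and J.~\'Swi\k{a}tkowski, Infinite groups with fixed point properties, \emph{Geom. Topol.} 13 (2009), 1229--1263.

\bibitem{BZ} M.~Boggi and P.~Zalesskii, Finite subgroups of the profinite completion of good groups, arXiv:2406.08639.

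\bibitem{Bondarenko} I.~V.~Bondarenko, Finite generation of iterated wreath products, \emph{Arch. Math.} 95 (2010), 301--308.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CN} I.~Chatterji and G.~Niblo, From wall spaces to CAT(0) cube complexes, \emph{Internat. J. Algebra Comput.} 15 (2005), 875--885.

\bibitem{EG} E.~Einstein and D.~Groves, Relatively geometric actions on CAT(0) cube complexes, arXiv:2010.14441.

\bibitem{FG} D.~Francoeur and A.~Garrido, Maximal subgroups of groups of intermediate growth, \emph{Adv. Math.} 340 (2018), 1067--1107.

\bibitem{GP} M.~E.~Garciarena and J.~M.~Petschick, Maximal subgroups in torsion branch groups, arXiv:2410.06783.

\bibitem{Genevois} A.~Genevois, Coning-off CAT(0) cube complexes, arXiv:1603.06513.

\bibitem{Gri} R.~I.~Grigorchuk, Degrees of growth of $p$-groups and torsion-free groups, \emph{Mat. Sb.} 126 (1985), 194--214.

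\bibitem{GM} D.~Groves and J.~F.~Manning, Hyperbolic groups acting improperly, arXiv:1808.02325.

\bibitem{Haglund} F.~Haglund, Finite index subgroups of graph products, \emph{Geom. Dedicata} 135 (2008), 167--209.

\bibitem{HW} F.~Haglund and D.~T.~Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem{Higman} G.~Higman, Finite groups having isomorphic images in every finite group of which they are homomorphic images, \emph{Quart. J. Math.} 6 (1955), 250--254.

\bibitem{JS} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, Simplicial nonpositive curvature, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 104 (2006), 1--85.

\bibitem{JM} K.~Juschenko and N.~Monod, Cantor systems, piecewise translations and simple amenable groups, \emph{Ann. of Math.} 178 (2013), 775--787.

\bibitem{KW} R.~Kropholler and G.~Wilkes, Profinite properties of RAAGs and special groups, arXiv:1603.07197.

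\bibitem{LOS} P.~Linnell, B.~Okun and T.~Schick, The strong Atiyah conjecture for right-angled Artin and Coxeter groups, \emph{Geom. Dedicata} 158 (2012), 261--266.

\bibitem{MS} G.~A.~Margulis and G.~A.~Soifer, Maximal subgroups of infinite index in finitely generated linear groups, \emph{J. Algebra} 69 (1981), 1--23.

\bibitem{Nek} V.~Nekrashevych, Palindromic subshifts and simple periodic groups of intermediate growth, \emph{Ann. of Math.} 187 (2018), 667--719.

\bibitem{OlBook} A.~Yu.~Olshanskii, \emph{Geometry of defining relations in groups}, Kluwer, 1991.

\bibitem{Ol93} A.~Yu.~Olshanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} 3 (1993), 365--409.

\bibitem{OOS} A.~Yu.~Olshanskii, D.~V.~Osin and M.~V.~Sapir, Lacunary hyperbolic groups, \emph{Geom. Topol.} 13 (2009), 2051--2140.

\bibitem{OpenAI} OpenAI, An infinite finitely presented simple amenable group, preprint, 2026, \url{github.com/openai/math}.

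\bibitem{Osin} D.~V.~Osin, Peripheral fillings of relatively hyperbolic groups, \emph{Invent. Math.} 167 (2007), 295--326.

\bibitem{Pervova} E.~L.~Pervova, Maximal subgroups of some non locally finite $p$-groups, \emph{Internat. J. Algebra Comput.} 15 (2005), 1129--1150.

\bibitem{Sageev} M.~Sageev, Codimension-1 subgroups and splittings of groups, \emph{J. Algebra} 189 (1997), 377--389.

\bibitem{Schreve} K.~Schreve, The strong Atiyah conjecture for virtually cocompact special groups, arXiv:1305.1071.

\bibitem{Wise} D.~T.~Wise, Cubulating small cancellation groups, \emph{Geom. Funct. Anal.} 14 (2004), 150--214.

\bibitem{Zhang} Y.~Zhang, Orbital graph structure of alternating full groups and simple torsion amenable groups of exponential growth, arXiv:2611.19571.

\end{thebibliography}

\end{document}
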